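# Defining equations of smooth varieties below the Eisenbud–Goto bound and extremal examples

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $X\subset\mathbb P^r$ be a smooth nondegenerate complex variety of dimension $n\ge2$, codimension $e\ge2$ and degree $d\ge e+2$. The regularity conjecture predicts equations of degree at most $d-e+1$ for $X$. We determine, in every dimension, when this degree is needed to cut out $X$ as a scheme. The sheaf $\mathcal I_X(d-e)$ fails to be generated exactly along the extremal lines of $X$, and such lines occur only for rational scrolls and the Veronese surface in $\mathbb P^4$. Furthermore, $X$ is cut out in degree $d-e+1-\min\{g-q,e-1\}$, where $g$ is the sectional genus and $q$ the irregularity. As a consequence we classify the smooth varieties of maximal asymptotic regularity.

## 0. Introduction

Let $X\subset\mathbb P^r$ be a smooth, irreducible, nondegenerate complex variety of dimension $n\ge2$, codimension $e\ge2$ and degree $d$. Write $g$ for its sectional genus, $q=h^1(\mathcal O_X)$, and $k=d-e$. A coherent sheaf $\mathcal F$ is $m$-regular when $H^i(\mathcal F(m-i))=0$ for all $i>0$, and $\operatorname{reg}\mathcal F$ is the least such $m$.

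**Regularity conjecture [EG], [GLP].** $\operatorname{reg}\mathcal I_X\le d-e+1$.

The conjecture comes with the problem of describing the varieties on its boundary. For curves both questions were settled by Gruson, Lazarsfeld and Peskine [GLP]: apart from low degrees, the extremal curves are rational and have a $(d-e+1)$-secant line. Noma [N1] improved their bound by a term depending on the genus. Lazarsfeld [L] proved the inequality for smooth surfaces. Kwak [K] proved it for smooth threefolds in $\mathbb P^5$ and found the extremal ones. It fails for singular varieties [MP].

In arbitrary dimension, Mumford [M] showed that $X$ is cut out as a scheme in degree $d$, and Noma [N3] studied whether degree $d-e+1$ suffices. Varieties *assumed* to have a long secant line, or an extremal curve section, are studied in [Be], [N2] and [BLPS]. Our purpose is to prove the converse implication for equations: if degree $d-e+1$ is needed, then a line is responsible.

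Call a line $\ell\subset\mathbb P^r$ *extremal* if $\mathcal I_X\otimes\mathcal O_\ell$ has $\mathcal O_\ell(-k-1)$ as a quotient. For $\ell\not\subset X$ this says that $X\cap\ell$ has length $d-e+1$. For $\ell\subset X$ it is a condition on the conormal bundle of $X$.

**Theorem 1.** *Suppose $d\ge e+2$, and let $x\in\mathbb P^r$. Then $\mathcal I_X(d-e)$ fails to be generated by global sections at $x$ if and only if $x$ lies on an extremal line. If an extremal line exists, then $X$ is a scroll over $\mathbb P^1$ or the Veronese surface in $\mathbb P^4$.*

The case $d=e+1$ is that of varieties of minimal degree, which are cut out by quadrics.

**Theorem 2.** *Put $l=\min\{g-q,e-1\}$. Then $\mathcal I_X(d-e+1-l)$ is globally generated.*

**Corollary 3.** *Suppose $k\ge2$, and let $a\ge1$. If $X$ has an extremal line, then*
$$a(k+1)\le\operatorname{reg}\mathcal I_X^a\le a(k+1)+(e-1)k .$$
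*Otherwise $\operatorname{reg}\mathcal I_X^a\le ak+(e-1)(k-1)$. Thus $\operatorname{reg}(\mathcal I_X^a)/a$ tends to $d-e+1$ exactly when $X$ has an extremal line.*

These results do not prove the regularity conjecture, nor do they classify the varieties with $\operatorname{reg}\mathcal I_X=d-e+1$. They solve the extremal problem for scheme-theoretic equations and for asymptotic regularity, with no restriction on dimension or degree.

We use the kernel sheaf of a projection from [L], and the determinantal equations of [GLP] as adapted to scrolls in [Be] and [NP]. The projection is chosen anew for each point, so its complicated fibres play no role. The saving in degree comes from a residue computation with adjoint forms.

## 1. Basic background

Let $H$ be the hyperplane class and $V=H^0(\mathcal O_{\mathbb P^r}(1))$. Let $V_x\subset V$ be the space of forms vanishing at $x$. A *scroll* is a projective bundle over a smooth curve, embedded with linear fibres. We use freely Kodaira vanishing and Mumford's theorem that a $0$-regular sheaf is globally generated.

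**Theorem 1.1 [SV].** *The bundle $K_X+(n-1)H$ is globally generated, unless $X$ is a scroll or $(X,H)=(\mathbb P^2,\mathcal O(2))$.*

The other exceptions in [SV], linear spaces and quadrics, are excluded by $e\ge2$.

**Theorem 1.2 [BEL].** *If $\mathcal I_X(s)$ is globally generated, then $H^i(\mathcal I_X^a(j))=0$ for $i>0$ and $j\ge(a+e-1)s-r$. In particular $\operatorname{reg}\mathcal I_X^a\le as+(e-1)(s-1)$.*

The last inequality follows because $H^i(\mathcal I_X^a(j))=H^i(\mathcal O_{\mathbb P^r}(j))$ for $i>n+1$.

**Lemma 1.3.** *Let $\bar C\to\mathbb P^e$ be birational onto a nondegenerate integral curve. Let $\theta_1,\dots,\theta_l$, with $l\le e-1$, be linearly independent rational differentials on $\bar C$. Then any $e$ points of a general hyperplane section are linearly independent, and the matrix of values of the $\theta_a$ at any $l$ of its points is invertible.*

*Proof.* The first assertion is the general position theorem [ACGH, Ch. III]. The linearly independent $l$-tuples at which the matrix is undefined or singular form a family of dimension at most $l-1$. Each lies on an $(e-l)$-dimensional family of hyperplanes. So a general hyperplane contains none of them. ∎

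## 2. Equations of smooth varieties and extremal examples

**Examples 2.0.** Let $Y=S(1,a_1,\dots,a_n)$, with all $a_i\ge2$, be a rational normal scroll of dimension $n+1$ and degree $e=1+\sum a_i$. Let $R$ be a ruling and $\ell$ the directrix line. For $k\ge2$, a smooth $X\in|H+kR|$ is nondegenerate of codimension $e$ and degree $e+k$. The quotient
$$\mathcal I_X\otimes\mathcal O_\ell\to\mathcal O_Y(-X)|_\ell=\mathcal O_\ell(-k-1)$$
shows that $\ell$ is extremal.

Since $n\ge2$, we may choose $X$ to contain $\ell$. Every trisecant line of $X$ lies in $Y$, so it is $\ell$ or lies in a ruling. Hence all trisecant lines of this $X$ are contained in $X$. This is why lines inside $X$ must be allowed in Theorem 1.

**Theorem 2.1.** *For $l=\min\{g-q,e-1\}$, the sheaf $\mathcal I_X(k+1-l)$ is globally generated.*

*Proof.* Fix $x\in\mathbb P^r$ and choose general $x_2,\dots,x_n\in V_x$. Then
$$S=X\cap\{x_3=\dots=x_n=0\},\qquad C=S\cap\{x_2=0\}$$
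are smooth and irreducible, and $C$ spans a $\mathbb P^{e+1}$ containing $x$.

Let $\pi:C\to\bar C$ be the map onto the normalization of the projection of $C$ from $x$, and let $m=\deg\pi$. The hyperplane bundle $A$ of $\bar C\to\mathbb P^e$ has degree at least $e$. Fix $x_0\in V\setminus V_x$ and a general $h\in V_x$, and put $s=x_0/h$. For $\varphi\in H^0(K_X+(n-1)H)$, let $\omega_\varphi\in H^0(K_C)$ be the residue of $\varphi/(x_2\cdots x_n)$.

We complete the proof after three lemmas.

**Lemma 2.2.** *The forms $\omega_\varphi$ fill a space of dimension $g-q$, and the map $\varphi\mapsto\operatorname{Tr}_\pi(s\omega_\varphi)$ has rank at least $l$.*

*Proof.* By Kodaira vanishing, $H^0(K_X+(n-1)H)$ maps onto $H^0(K_S+H)$. So the $\omega_\varphi$ fill the annihilator $\Phi$ of $H^1(\mathcal O_S)\subset H^1(\mathcal O_C)$, and $\dim\Phi=g-q$. If $m=1$, we are done.

Suppose $m\ge2$. We first show that the Albanese map $\alpha$ of $S$, restricted to $C$, factors through $\pi$. Consider triples $(\lambda,z,z')$, where $\lambda$ is a line through $x$ and $z\ne z'$ are points of $S\cap\lambda$ other than $x$. Let $\Sigma$ resolve the closure of a component which dominates $S$ through $z$. It is a surface, because $S$ is not a cone.

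Let $H_1,H_2,\bar H$ be the hyperplane classes pulled back to $\Sigma$ by $z$, by $z'$ and by the direction of $\lambda$. Then $H_2-\bar H$ is effective. The section $z\wedge z'$ vanishes on a divisor $\Delta\sim H_1+(H_2-\bar H)$, on which $\alpha(z)-\alpha(z')=0$. Let $\Theta$ be the pullback of an ample class by $\alpha(z)-\alpha(z')$. It is nef and $\Theta\cdot\Delta=0$, so $\Theta\cdot H_1=0$. Since $H_1^2>0$, the Hodge index theorem gives $\Theta\equiv0$. Thus $\alpha(z)-\alpha(z')$ is constant, and the constant is $0$ because $\Delta\ne\emptyset$. As $C$ is general, this gives the factorization.

It follows that $H^1(\mathcal O_S)\subset\pi^*H^1(\mathcal O_{\bar C})$. Hence $\Phi$ contains every holomorphic form of trace zero.

Pull the blow-up of $\mathbb P^{e+1}$ at $x$ back to $\bar C$. This gives a ruled surface, namely the total space of $A$, with fibre coordinate $x_0$, completed by a section at infinity. The curve $C$ embeds in it with an equation
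$$P=\sum_{i=0}^m a_ix_0^i,\qquad a_i\in H^0(\bar C,(m-i)A+D_0),$$
where $D_0$ is the divisor of $a_m$. For $\psi\in H^0(K_{\bar C}+A+D_0)$, the form $\omega=\psi\,x_0^{m-2}/P'(x_0)$ is holomorphic on $C$ by adjunction. Euler's trace formulas give
$$\operatorname{Tr}\omega=0,\qquad \operatorname{Tr}(x_0\omega)=\psi/a_m .$$
So the rank in question is at least $h^0(K_{\bar C}+A+D_0)\ge e-1$. ∎

Choose $\varphi_1,\dots,\varphi_l$ such that the $\theta_a=\operatorname{Tr}_\pi(s\omega_{\varphi_a})$ are independent. Then choose a general $x_1\in V_x$. The space $L=\{x_1=\dots=x_n=0\}\simeq\mathbb P^e$ meets $X$ transversally in a set $\Gamma$ of $d$ points, none of them on $x_0=0$.

We work in the chart $x_0=1$, and regard the affine part of $L$ as a vector space $T$ with origin $x$. Put
$$c_{a,z}=(\omega_{\varphi_a}/dx_1)(z)\qquad(z\in\Gamma).$$
The residue theorem gives $\sum_z c_{a,z}=0$. For a general linear form $t$ on $T$, define
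$$\xi_a(t)=\sum_{z\in\Gamma\setminus\{x\}}c_{a,z}\,\frac{z}{t(z)}\in T .$$

**Lemma 2.3.** *Given $0\ne\xi_0\in T$, the vectors $\xi_0,\xi_1(t),\dots,\xi_l(t)$ are linearly independent for general $t$.*

*Proof.* Let $\mathbb Cv_1,\dots,\mathbb Cv_\nu$ be the lines joining $x$ to the other points of $\Gamma$. They correspond to the points of a general hyperplane section of $\bar C$. We have
$$\xi_a(t)=\sum_j\gamma_{aj}\,v_j/t(v_j),$$
where $\gamma_{aj}$ is the sum of the $c_{a,z}$ over the $j$-th fibre of $\pi$.

With $\tau=x_1/h$, we have $d(x_1/x_0)=d\tau/s$ on these fibres. So $\gamma_{aj}$ is the value of $\theta_a/d\tau$ at the $j$-th point, and Lemma 1.3 applies.

Since the $v_j$ span $T$ and $l<e$, we may assume that $\xi_0,v_1,\dots,v_l$ are independent. Choose $t_0$ vanishing on $v_1,\dots,v_l$ and on no other $v_j$. Choose $t_1$ with $t_1(v_j)=1$ for $j\le l$. Then
$$\lim_{\epsilon\to0}\epsilon\,\xi_a(t_0+\epsilon t_1)=\sum_{j\le l}\gamma_{aj}v_j ,$$
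and the matrix $(\gamma_{aj})_{a,j\le l}$ is invertible. ∎

Take a general $t$, so that it separates the points of $\Gamma\cup\{x\}$, and extend it to an element of $V_x$. Complete $x_0,\dots,x_n,t$ to a basis of $V$ by $y_1,\dots,y_{e-1}\in V_x$. The projection
$$f=(x_0:\dots:x_n:t):X\to\mathbb P^{n+1}$$
is finite. Its nonempty fibres over the line $\Lambda=\{x_1=\dots=x_n=0\}$ are reduced points. Hence $f$ is birational onto a hypersurface of degree $d$, which $\Lambda$ meets transversally, and $f$ is an embedding over a neighbourhood of $\Lambda$.

Let $p\in\Lambda$ be the image of $x$. It lies on $f(X)$ only if $x\in X$. Following [L], put
$$F=\mathcal O\oplus\mathcal O(-1)^{e-1},\qquad w=(1,y_1,\dots,y_{e-1}):F\to f_*\mathcal O_X,\qquad E=\ker w .$$
The map $w$ is surjective near $\Lambda$, though perhaps not everywhere. So $E$ is reflexive of rank $e$ and locally free near $\Lambda$, and $\det E=\mathcal O(-d-e+1)$.

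A section of $E(j)$ is a form $G_0+\sum G_iy_i$ of degree $j$ vanishing on $X$. Also, a linear form $Q=\beta_0t+\sum\beta_iy_i$ on $T$ defines a section $(\beta_0t,\beta_1,\dots,\beta_{e-1})$ of $E|_\Lambda$ near $p$. Denote its value in the fibre $E(p)$ by $[Q]$.

**Lemma 2.4.** (1) *$E^*(-2)$ is generated by global sections at $p$.*

(2) *There are sections $\tilde\varphi_a\in H^0(E^*(-3))$ with $\tilde\varphi_a([Q])=-Q(\xi_a(t))$ for all $Q\in T^*$.*

*Proof.* Let $\mathcal K=[F\to f_*\mathcal O_X]$, placed in degrees $0$ and $1$. By duality for $f$, the complex $\mathcal G=R\mathcal Hom(\mathcal K,\mathcal O)$ is a sheaf, and there is an exact sequence
$$0\to F^*\to\mathcal G\to f_*\omega_X(n+2)\to0 .$$
The natural map $\mathcal G\to E^*$ is an isomorphism near $\Lambda$.

By Serre duality, $H^i(\mathcal G(-2-i))$ is dual to $\mathbb H^{n+1-i}(\mathcal K(i-n))$. This group vanishes

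- for $1\le i<n$, by Kodaira vanishing;
- for $i=n$, because $H^0(\mathcal O_X)=\mathbb C$;
- for $i=n+1$, because $X$ is nondegenerate.

So $\mathcal G$ is $(-2)$-regular, which proves (1).

Since $H^1(F^*(-3))=0$, the form $\varphi_a$ lifts to $\mathcal G(-3)$, and so gives a section $\tilde\varphi_a$ of $E^*(-3)$. View it as a rational section of $F^*(-3)$ with a simple pole along $f(X)$.

For $z\in\Gamma$, write $f(X)$ near $f(z)$ as a graph $t=u(x_1,\dots,x_n)$, and write $\varphi_a=c\,dx_1\wedge\dots\wedge dx_n$. Up to a global sign, which we absorb into $\tilde\varphi_a$, the polar part is $c\,w/(t-u)$ and $c(z)=c_{a,z}$.

As $F^*(-3)$ is a sum of negative line bundles, the restriction of $\tilde\varphi_a$ to $\Lambda$ is the sum of its polar parts:
$$\tilde\varphi_a|_\Lambda=\sum_{z\in\Gamma}\frac{c_{a,z}}{t-t(z)}\,\bigl(1,y_1(z),\dots,y_{e-1}(z)\bigr).$$
Pairing with $(\beta_0t,\beta_1,\dots,\beta_{e-1})$ gives
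$$\beta_0\sum_z c_{a,z}+\sum_z\frac{c_{a,z}\,Q(z)}{t-t(z)} .$$
The first sum is zero, and $Q(x)=0$. Setting $t=0$ proves (2). ∎

We now return to Theorem 2.1. Wedge $\tilde\varphi_1,\dots,\tilde\varphi_l$ with $e-1-l$ sections of $E^*(-2)$. This gives sections of
$$\Bigl(\textstyle\bigwedge^{e-1}E^*\Bigr)^{**}(-2(e-1)-l)\simeq E(k+1-l).$$
By Lemmas 2.3 and 2.4, the $\tilde\varphi_a(p)$ are independent, and the values of these sections at $p$ span their annihilator in $E(p)$.

*Case I: $x\notin X$.* Evaluation of a form at $x$ is a nonzero functional on $E(p)=F(p)$ which kills every $[Q]$. Since the $\xi_a(t)$ are independent, it is not a combination of the $\tilde\varphi_a(p)$. So one of our equations does not vanish at $x$.

*Case II: $x\in X$.* Here $T$ is the normal space of $X$ at $x$, and $Q\mapsto[Q]$ identifies $T^*$ with $E(p)$. Under this identification, the value of a section at $p$ is the differential at $x$ of the corresponding form.

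Given $\xi_0\ne0$, choose $t$ as in Lemma 2.3. We obtain an equation of degree $k+1-l$ whose differential does not kill $\xi_0$. So these differentials span the conormal space, and Nakayama's lemma completes the proof. ∎

We turn to scrolls. Let $X=\mathbb P(\mathcal E)$ be a scroll over a curve $B$ of genus $q$. The bundle $M=\ker(V\otimes\mathcal O_B\to\mathcal E)$ has rank $e+1$ and degree $-d$.

Fix $x\in\mathbb P^r$. Put $D=0$ if $x\notin X$, and $D=b$ if $x\in X$ lies over $b\in B$. Put $\delta=d-\deg D$. The cokernel of $V_x\otimes\mathcal O_B\to\mathcal E$ is $\mathcal O_D$. So its kernel $K_x$ has rank $e$ and degree $-\delta$, and evaluation at $x$ gives an exact sequence
$$0\to K_x\to M\to\mathcal O_B(-D)\to0 .$$

We need two observations.

(a) *If $x\in X$, the fibre $K_x(b)\subset V$ is the conormal space of $X$ at $x$.* Let $\eta$ be a local section of $K_x$. Let $\gamma$ be a local section of $X\to B$ through $x$, lifted to the affine cone. Differentiating $\eta(\gamma)=0$ and $\eta(x)=0$ at $b$ gives $\eta(b)(\gamma'(b))=0$. So $K_x(b)$ lies in the conormal space, and both have dimension $e$.

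(b) *We have $K_x\simeq\ker(W\otimes\mathcal O_B\to A)$, where $A$ is a line bundle of degree $\delta$ and $W\subset H^0(A)$ is base point free of dimension $e+1$.* To see this, divide the image of $V_x\otimes\mathcal O_B$ in $\mathcal E$ by the trivial subbundle spanned by $n-1$ general elements of $V_x$.

**Lemma 2.5.** *Suppose $H^1(K_x\otimes L_0)=0$ for a nonspecial line bundle $L_0$ with $h^0(L_0)=\delta-e$. Then $\mathcal I_X(k)$ is generated at $x$.*

*Proof.* Put $L_1=L_0(D)$, so that $h^0(L_1)=k$. Consider the matrix of linear forms
$$u:H^0(M\otimes L_1)\otimes\mathcal O_{\mathbb P^r}(-1)\to H^0(L_1)\otimes\mathcal O_{\mathbb P^r}.$$
At a point of $X$ over a general $b'\in B$, its image lies in $H^0(L_1(-b'))$. So its $k\times k$ minors vanish on $X$.

Since $H^1(K_x\otimes L_1)=0$, the map $u(x)$ has kernel $H^0(K_x\otimes L_1)$ and image $H^0(L_0)$. If $x\notin X$, some minor is therefore nonzero at $x$.

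If $x\in X$, then $u(x)$ has corank one. The differentials of the minors then span the image of the evaluation map $H^0(K_x\otimes L_1)\to K_x(b)$. This map is onto because $H^1(K_x\otimes L_0)=0$. Now apply (a). ∎

**Proposition 2.6.** *If $X$ is a scroll with $q\ge1$, then $\mathcal I_X(k)$ is globally generated.*

*Proof.* Let $L_0$ be general of degree $\delta-e+q-1$. By Lemma 2.5, it is enough to rule out $H^1(K_x\otimes L_0)\ne0$.

Assume this group is nonzero. Put $N=L_0\otimes\omega_B^{-1}$ and $P=A\otimes N^{-1}$, with $A$ and $W$ as in (b). The bundle $P$ is general of degree $e+q-1$. So it is nonspecial and base point free, with $h^0(P)=e$.

By duality there is a surjection $K_x\to N^{-1}(-Z)$ for some $Z\ge0$. Pushing out gives a rank two quotient $\mathcal R$ of $W\otimes\mathcal O_B$ with
$$0\to N^{-1}(-Z)\to\mathcal R\to A\to0 .$$
The space $W$ injects into $H^0(\mathcal R)$, and a general element of $W$ gives
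$$0\to\mathcal O_B\to\mathcal R\to P(-Z)\to0 .$$
Hence $h^0(P(-Z))\ge e$. Therefore $Z=0$, $W=H^0(\mathcal R)$, and every section of $P$ lifts to $\mathcal R$. The extension class thus annihilates the image of
$$H^0(\omega_B)\otimes H^0(P)\to H^0(\omega_B\otimes P).$$

This map is surjective. For $e=2$ it is injective by the base point free pencil trick, and both sides have dimension $2q$. For $e>2$, by induction its image contains the hyperplane $H^0(\omega_B\otimes P(-b'))$, for general $b'$. It also contains a section not vanishing at $b'$.

So $\mathcal R=\mathcal O_B\oplus P$. The induced map $P\to A$ is nonzero, and its divisor $D'\in|N|$ is the base divisor of the hyperplane $H^0(P)\subset W$. Since $N$ is nontrivial, $D'$ is a nonempty fibre of the map $B\to\mathbb P^e$ given by $W$.

But $N$ is general in a $q$-dimensional family. Hence $q=1$, the fibre $D'$ is general, and the image curve is not rational. The image therefore has degree at least $e+1$. As $\deg D'=\delta-e$, we get $(\delta-e)(e+1)\le\delta$, that is, $\delta\le e+1$.

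On the other hand, $\mathcal E$ is ample on an elliptic curve, so $d=h^0(\mathcal E)\ge r+1\ge e+3$. This contradicts $\delta\ge d-1$. ∎

**Proposition 2.7.** *Let $X$ be a scroll over $\mathbb P^1$ with $k\ge2$. If $x$ lies on no extremal line, then $\mathcal I_X(k)$ is generated at $x$.*

*Proof.* All summands of $K_x$ are negative. So Lemma 2.5 applies with $L_0=\mathcal O(\delta-e-1)$, unless
$$K_x=M_0\oplus\mathcal O(-\delta+e-1),\qquad M_0=\mathcal O(-1)^{e-1}.$$
Assume this splitting, and choose $x_0\in V\setminus V_x$. Put
$$\mathcal F_+=(V_x\otimes\mathcal O)/M_0,\qquad \mathcal F=\mathcal O\,x_0\oplus\mathcal F_+,\qquad M'=M/M_0,\qquad K'=K_x/M_0 .$$
The bundle $\mathcal F_+$ is globally generated of degree $e-1$, and $H^0(\mathcal F_+)=V_x$. The bundle $M'=\ker(\mathcal F\to\mathcal E)$ has rank two, degree $-k-1$ and no sections. So both of its summands have degree at least $-k$.

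*Claim. $\mathcal F_+$ is ample.*

Otherwise $\mathcal F_+$ has a trivial quotient. Then there is a line $\ell\ni x$ such that $M_0$ maps to zero in $U\otimes\mathcal O$, where $U=H^0(\mathcal O_\ell(1))$. Let $\mu:M'\to U\otimes\mathcal O$ be the induced map. As schemes, $X\cap\ell=\mathbb P(\operatorname{coker}\mu)$. There are three possibilities.

- If $\ell\not\subset X$, the cokernel is cyclic of length $k+1$. So $\ell$ is extremal.
- If $\ell$ lies in a ruling, the cokernel is $\mathbb C^2$ at one point. This gives $k+1=2$, which is excluded.
- Otherwise $\ell$ is a section of $X\to\mathbb P^1$. Then $\operatorname{coker}\mu=\mathcal O(1)$ and $\ker\mu=\mathcal O(-k)$. The rank $e$ bundle $\ker(M\to U\otimes\mathcal O)$ equals $K_y$ for every $y\in\ell$, so by (a) it is $N^*_{X/\mathbb P^r}(1)|_\ell$. It maps onto $\ker\mu$, and again $\ell$ is extremal.

This proves the claim.

Let $\mathcal T=\ker(S^k\mathcal F\to S^k\mathcal E)$. Since $S^kV\to H^0(S^k\mathcal F)$ is onto, sections of $\mathcal T$ lift to equations of $X$ of degree $k$. There is a Koszul sequence
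$$0\to\det M'\otimes S^{k-2}\mathcal F\to M'\otimes S^{k-1}\mathcal F\to\mathcal T\to0 .$$
Filter its first two terms by the order in $\mathcal F_+$. On graded pieces the first map is induced by contraction with evaluation at $x$, which is an injection $\det M'\to M'$ with image $K'(-D)$. Its cokernel $\mathcal C$ fits into
$$0\to K'|_D\to\mathcal C\to\mathcal O(-D)\to0 .$$

We obtain an exact sequence $0\to\mathcal J\to\mathcal T\to\mathcal C\to0$, where $\mathcal J$ is filtered with quotients
$$\mathcal C\otimes S^j\mathcal F_+\quad(1\le j\le k-2),\qquad M'\otimes S^{k-1}\mathcal F_+ .$$
By the claim, none of these has $H^1$. So $H^0(\mathcal T)\to H^0(\mathcal C)$ is onto.

If $x\notin X$, then $\mathcal T\to\mathcal C=\mathcal O$ is the coefficient of $x_0^k$. We get an equation not vanishing at $x$.

If $x\in X$, the differential of an equation at $x$ is its coefficient of $x_0^{k-1}$, which lies in $H^0(\mathcal F_+)$. This coefficient maps $\mathcal J$ onto $\mathcal F_+(-b)$, and the kernel has no $H^1$. For $k\ge3$ this follows from the filtration. For $k=2$ the kernel is $K'\otimes\mathcal F_+=\mathcal F_+(-2)$.

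So the differentials contain $H^0(\mathcal F_+(-b))$, which has dimension $e-1$. A section of $\mathcal T$ lifting a generator of $K'|_b\subset\mathcal C$ has a differential which does not vanish at $b$. The differentials therefore span the whole $e$-dimensional conormal space. ∎

**Proof of Theorem 1.** If $\ell$ is extremal, every section of $\mathcal I_X(k)$ maps to zero in the quotient $\mathcal O_\ell(-1)$. So $\mathcal I_X(k)$ is generated at no point of $\ell$.

For the converse, suppose first that $K_X+(n-1)H$ is globally generated. Then $g-q\ge1$ by Lemma 2.2, and $\mathcal I_X(k)$ is globally generated by Theorem 2.1. The same conclusion holds for irrational scrolls by Proposition 2.6. None of these varieties has an extremal line.

By Theorem 1.1, there remain the rational scrolls and the Veronese surface in $\mathbb P^4$. The former are covered by Proposition 2.7. For the latter $k=2$, and it is classical that its trisecant lines fill $\mathbb P^4$. The surface contains no line and is cut out by cubics, so these lines are extremal. ∎

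**Proof of Corollary 3.** If $X$ has no extremal line, apply Theorem 1 and Theorem 1.2 with $s=k$.

If $\ell$ is extremal, the upper bound follows from Theorem 2.1 and Theorem 1.2 with $s=k+1$. For the lower bound, $\mathcal I_X^a\otimes\mathcal O_\ell$ has the quotient $\mathcal O_\ell(-a(k+1))$. So $\mathcal I_X^a(j)$ is not globally generated for $j<a(k+1)$. ∎
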